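\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}

\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\G}{{\mathcal G}_\ell}
\newcommand{\A}{{\mathcal A}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\End}{{\rm End}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\ket}[1]{|#1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\begin{document}

\title[From matrix units to quantum Fourier transforms]{From matrix units to quantum Fourier transforms over finite solvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


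\begin{abstract}
We construct quantum circuits of polynomial size for the Fourier transform of every finite solvable group, and more generally of every finite group whose non-abelian composition factors have bounded order. The group may be given by permutations, by matrices over a finite field or as a black box. There is no restriction on its derived length or on the primes dividing its order, and no information about its representations is supplied. The circuits are found in quantum polynomial time. They come from a description of matrix units of the complex group algebra by subgroups and transversals, modelled on the one that Jespers, Olteanu and del R\'io gave for rational group algebras of nilpotent groups.
\end{abstract}

\maketitle

\section{Introduction}

The Fourier transform of a finite group $G$ is the Wedderburn isomorphism of $\C G$, rescaled so that it is unitary. If $\rho$ runs through a complete set of inequivalent irreducible unitary matrix representations of $G$, of degrees $d_\rho$, then it is the map
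\begin{equation}\label{FT}
\ket{g}\longmapsto \sum_{\rho}\sqrt{\frac{d_\rho}{|G|}}\;\sum_{i,j}\rho(g)_{ij}\,\ket{\rho}\ket{i}\ket{j}.
\end{equation}
Any choice of the matrices is allowed. Fast classical algorithms for \eqref{FT} were found by Beth for solvable groups \cite{Bet}, by Baum for supersolvable groups \cite{Bau} and by Umans in general \cite{Uma}. These necessarily take at least $|G|$ steps. On a quantum computer one asks for a circuit whose size is polynomial in the number of bits needed to write down a group element. Such circuits exist for abelian groups \cite{Sho,Kit}, and the algorithms for factoring and discrete logarithms rest on them. Which non-abelian groups admit them is a basic problem in the theory of quantum algorithms; see the survey \cite{CvD}.

Positive answers have been obtained one family at a time. H{\o}yer treated certain metacyclic groups \cite{Hoy} and Beals the symmetric groups \cite{Bea}. Moore, Rockmore and Russell \cite{MRR} gave a general framework, which applies when a group has a suitable tower of subgroups with computable branching data. It covers metabelian groups and various wreath products, among others. P\"uschel, R\"otteler and Beth \cite{PRB} proposed the classical recursion for solvable groups as a route to quantum circuits, and carried this out for the $2$-groups with a cyclic subgroup of index $2$. In general that recursion needs circuits for intertwining operators at every level, and it does not bound their size. Meanwhile, Watrous \cite{Wat} and Ivanyos, Magniez and Santha \cite{IMS} showed that the main structural questions about solvable groups can be answered in quantum polynomial time. To our knowledge, the problem for the Fourier transform has remained open for solvable groups, and even for $p$-groups.

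Our starting point is a result on rational group algebras. For nilpotent $G$, Jespers, Olteanu and del R\'io \cite[Theorem 4.5, Corollary 4.10]{JOR} showed that each simple component of $\Q G$ has matrix units $t^{-1}\beta t'$. Here $\beta$ is one explicit idempotent attached to a pair of subgroups, and $t,t'$ range over an explicit set of group elements. Such a matrix unit may involve exponentially many elements of $G$, but it has a short name, and no character table is needed to find it. Now \eqref{FT} is the change of basis from group elements to matrix units. So one may try to carry it out by converting names into names. Two things stand in the way. The names must be unique, since otherwise the computation leaves a record that destroys interference. Also, a solvable group need not be monomial, so pairs of subgroups do not reach all its representations.

In Section~2 we fix the model of computation and a way of naming subgroups and cosets. In Section~3 we compute unique representatives for the orbits of affine actions. The method there is the one of Luks \cite{Luk,Luk2} and Babai and Luks \cite{BL}, adapted to our setting. In Section~4 we build the matrix units one chief factor at a time. The algebra behind each step is Clifford theory, in the form of character triples \cite[Chapter 11]{Isa}. We store the projective representations that arise as extra coordinates of the group elements. This makes the costs of successive steps add rather than multiply, and it leads to our main result, Theorem~\ref{main}: \emph{the Fourier transform can be computed in quantum polynomial time for all finite groups whose non-abelian composition factors have bounded order, and in particular for all finite solvable groups.} In Section~5 we give applications. We also show that removing the bound altogether would give a polynomial-time quantum algorithm for the isomorphism of rigid graphs.

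\section{Preliminaries}

Throughout, $\ell\ge 4$ is a fixed integer, and $\G$ is the class of finite groups whose non-abelian composition factors have order at most $\ell$. This class contains the solvable groups and is closed under subgroups, quotients and extensions. All constants and polynomials may depend on $\ell$. The group of complex $k$-th roots of unity is denoted $\mu_k$. Roots of unity are stored exactly, as elements of $\Q/\Z$. For a matrix $Y$ we put $\ket{Y}=\sum_{i,j}Y_{ij}\ket{i}\ket{j}$.

A \emph{black-box group} \cite{BS} is a finite group whose elements are encoded by bit strings of a fixed length. It is given by generators and by oracles for products and inverses. We always assume that each element has exactly one encoding and that the oracles can be queried in superposition. For permutation groups and matrix groups over finite fields the oracles are small circuits. Our circuits consist of one- and two-qubit gates and oracle calls. They may use work qubits, which start in the state $\ket0$ and must be returned to it. Errors are measured in the operator norm.

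A function is \emph{efficient} if a quantum algorithm evaluates it in polynomial time with bounded error. It must be a function, that is, all successful runs must give the same answer. A deterministic polynomial-time algorithm that calls efficient functions defines an efficient function. Factoring integers, taking discrete logarithms in finite fields \cite{Sho} and factoring polynomials over finite fields \cite{Ber} are efficient.

A family of isometries $U_x$ is \emph{efficient} if, for every $\epsilon>0$, the map $\ket{x}\ket{v}\mapsto\ket{x}U_x\ket{v}$ is implemented with error $\epsilon$ by a circuit that can be constructed in time polynomial in the input length and $\log(1/\epsilon)$. By amplification and uncomputation \cite{BBBV}, the map $\ket{x}\ket0\mapsto\ket{x}\ket{f(x)}$ has such circuits whenever $f$ is efficient. It follows that the maps below form efficient families:
\begin{itemize}
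\item $\ket{x}\mapsto\ket{f(x)}$, for an efficient bijection $f$ with efficient inverse;
\item $\ket{x}\mapsto f(x)\ket{x}$, for an efficient function $f$ whose values are roots of unity.
\end{itemize}
So do the Fourier transforms of the groups $\Z/p\Z$ \cite{Kit}, and the members of a fixed finite list of unitary matrices with algebraic entries. A product of polynomially many such maps, selected by an efficient function, is again efficient.

We use three further results.

\begin{theorem}[\cite{IMS}, building on \cite{BB}]\label{ims}
For black-box groups $S\in\G$ there are bounded-error quantum polynomial-time algorithms for the following tasks.
\begin{enumerate}
\item Compute $|S|$ and a composition series of $S$.
\item Decide whether an element lies in a subgroup given by generators and, if so, express it as a straight-line program in those generators.
\item Find generators of a normal subgroup $N$, given a function on $S$ whose fibres are the cosets of $N$.
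\end{enumerate}
\end{theorem}

In (3) we say that the function \emph{hides} $N$. By (2) we can discard redundant generators, and we always do so. We can also compute normal closures and derived subgroups, and evaluate a homomorphism that is known on generators.

\begin{theorem}[\cite{Ron}]\label{ronyai}
Given an oracle for factoring polynomials over finite fields, the following can be done in deterministic polynomial time: find a proper non-zero invariant subspace of a set of matrices over $\F_p$, or decide that there is none; find the primitive central idempotents of a semisimple algebra of matrices over $\F_p$.
\end{theorem}

\begin{theorem}[\cite{BCP}]\label{bcp}
There is a constant $c\ge1$ such that every primitive permutation group of degree $m$ in $\G$ has order at most $m^c$.
\end{theorem}

A \emph{frame} of a group $S$ is a subnormal series $S=S_0\rhd S_1\rhd\dots\rhd S_k=1$ together with ordered transversals $R_i$ of $S_i$ in $S_{i-1}$, each beginning with $1$. We require that $R_i$ is either a list of at most $\ell$ elements, or has the form $\{1,g_i,\dots,g_i^{p_i-1}\}$ with $p_i$ prime. In the second case only $g_i$ and $p_i$ are stored. Each element of $S$ is uniquely a product $r_1\cdots r_k$ with \emph{digits} $r_i\in R_i$. We order $S$ lexicographically by digits.

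Two choices are made before any circuit is built, and are afterwards treated as part of the input. The first is a frame of the given group $G$, obtained from Theorem~\ref{ims}(1). The second is a list of random bit strings, used only to select primitive elements of finite fields. The fields that we meet have descriptions of at most $L$ bits, with $L$ polynomial in the input length, so there are at most $2^{L+1}$ of them. A random element of such a field is primitive with probability $\Omega(1/L)$. Hence, with probability at least $1-\epsilon$, a list of $O(L(L+\log(1/\epsilon)))$ strings yields a primitive element of every one of these fields. Taking the first such element makes the choice an efficient function of the field.

\begin{lemma}\label{names}
Let $S\in\G$ be a framed black-box group and $H$ a subgroup given by generators. The following are efficient.
\begin{enumerate}
\item The least element of a coset $gH$; a numbering of the left cosets of $H$ by $1,\dots,[S:H]$, and its inverse; and a frame of $H$, called its standard frame, that does not depend on the given generators.
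\item The standard frame of a normal subgroup of $H$ hidden by an efficient function; and the least preimage of an element under an efficient homomorphism from $H$ onto a black-box group.
\item For normal subgroups $N<C$ of $S$, a chief factor $E/N$ of $S$ with $E\le C$. It comes with a basis if it is abelian, and with its simple direct factors otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Digits are efficient by Theorem~\ref{ims}(2). Put $H_i=H\cap S_i$. The $i$-th digit hides $H_i$ in $H_{i-1}$, so we can find all the $H_i$. The image $\overline H_i$ of $H_{i-1}$ in $S_{i-1}/S_i$ is small or has prime order, so we can lift any of its elements to $H_{i-1}$. Multiply $g$ on the right by an element of $H_0$ to make the first digit least, then by an element of $H_1$ to make the second digit least, and so on. This gives the least element of $gH$. It also shows that an element is least in its coset if and only if, for each $i$, its $i$-th digit is least in its coset modulo $\overline H_i$. So the least elements form a product set, and we number them in mixed radix. For the standard frame take the series $(H_i)$, omitting repetitions. In a small factor use the least elements of the cosets of $H_i$. In a factor of prime order use the powers of the least element of $H_{i-1}$ with $i$-th digit $g_i$.

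(2) This follows from Theorem~\ref{ims} and (1). Note that it covers the centralizer of a normal section $E/N$. That subgroup is hidden by the least elements of the cosets $he_jh^{-1}N$, where the $e_j$ generate $E$.

(3) Let $C_i$ be the last term of the standard frame of $C$ that is not contained in $N$. Then $C_iN/N$ is subnormal in $S/N$, and it is small or has prime order. By inspection we find a simple subnormal subgroup $T/N$ inside it. If $T/N$ is non-abelian, its normal closure is a minimal normal subgroup of $S/N$, whose simple factors are the conjugates of $T/N$. If $T/N$ has order $p$, its normal closure is a $p$-group. In the last non-trivial term of the derived series of that group, take the kernel of the $p$-th power map. This is a non-zero $\F_pS$-module, and Theorem~\ref{ronyai} provides a simple submodule.
\end{proof}

From now on every subgroup is stored through its standard frame. Thus anything computed from a subgroup depends only on the subgroup and on the ambient frame.

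\section{Representatives of orbits}

Luks \cite{Luk2} computed stabilizers of vectors in solvable matrix groups whose orders involve only small primes, and Miyazaki \cite{Miy} extended his methods to groups with bounded composition factors. We need representatives of orbits as well, for affine actions and arbitrary primes, so we give the argument in full. The first lemma is an effective form of the classical structure theory of primitive linear groups.

\begin{lemma}\label{linear}
There is a constant $c_1$ with the following property. Let a framed group in $\G$ act linearly and irreducibly on $V=\F_p^m$, with image $L\le\GL(V)$. Then one can efficiently find either
\begin{enumerate}
\item a decomposition $V=V_1\oplus\dots\oplus V_k$, with $k\ge2$, whose summands are permuted primitively by $L$, or
\item an abelian normal subgroup of $L$ of index at most $m^{c_1}$.
\end{enumerate}
\end{lemma}

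\begin{proof}
We handle subgroups of $L$ through their preimages, using Lemma~\ref{names}. Start with $B_0=1$. Given a normal subgroup $B_j$ with centre $A_j$, stop if $C_L(B_j)=A_j$. Otherwise choose a chief factor $E_j/A_j$ of $L$ with $E_j\le C_L(B_j)$, and put $B_{j+1}=B_jE_j$. The groups $B_j$ increase strictly, so the process ends with a normal subgroup $B$ whose centre $A$ equals $C_L(B)$. The $E_j$ generate $B$ and commute with one another. The centre of $E_j$ is $E_j$ or $A_j$. Hence $B/A$ is the direct product of the chief factors $E_j/A_j$ for which $E_j$ is non-abelian. From here on, $j$ runs through these indices.

By Clifford's theorem $V$ is a semisimple $B$-module, and $L$ permutes its homogeneous components transitively. We find them by Theorem~\ref{ronyai}. If there are at least two, we merge them along a maximal system of blocks and obtain (1).

Suppose that there is only one. Then the algebra spanned by $B$ is simple. Thus $A$ is cyclic and spans a field of degree at most $m$ over $\F_p$. Moreover $B$ has a faithful simple module of dimension at most $m$ over $\overline{\F}_p$. This module is a tensor product of faithful simple modules for the $E_j$, up to a linear character of $A$.

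If $E_j/A_j$ is abelian, the elements of a transversal of $A_j$ act on the corresponding factor as eigenvectors for conjugation by $E_j$, with distinct characters. They therefore form a basis of its endomorphism algebra, and the factor has dimension $[E_j:A_j]^{1/2}$. If $E_j/A_j$ is a product of $k$ non-abelian simple groups, their preimages commute with one another, because commutation is a bimultiplicative map from perfect groups to $A_j$. The factor then has dimension at least $2^k$, whereas $[E_j:A_j]\le\ell^k$. Consequently
$$[B:A]\le m^{\log_2\ell}.$$

The group $L$ induces at most $m$ automorphisms on $A$, since these are field automorphisms. The automorphisms that it induces on $E_j/A_j$, together with the translations, generate a primitive group on $E_j/A_j$. By Theorem~\ref{bcp} there are at most $[E_j:A_j]^c$ of them. An automorphism of $B$ that is trivial on $A$ and on $B/A$ is given by an element of $\Hom(B/A,A)$, and this group has order at most $[B:A]$. Since $C_L(B)=A$, we get $[L:A]\le m\,[B:A]^{c+1}$. This gives (2), with $c_1=1+(c+1)\log_2\ell$.
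\end{proof}

\begin{proposition}\label{orbits}
Let a framed group $H\in\G$ act on $X=\F_p^m$ by affine transformations, given on generators. There is an efficient function $v\mapsto v^\flat$ that is constant on orbits and satisfies $v^\flat\in Hv$. The stabilizer of $v^\flat$, and the least $t\in H$ with $tv^\flat=v$, are efficient as well. The running time is polynomial in $m$, $\log p$ and the size of the description of $H$.
\end{proposition}

\begin{proof}
By \emph{solving} $(H,X)$ at $v$ we mean finding $v^\flat$, its stabilizer and some element carrying $v$ to $v^\flat$. Lemma~\ref{names} then gives the least $t$. Let $V$ be the space of translations of $X$ and $L\le\GL(V)$ the group of linear parts of $H$. We describe two reductions and a base case.

(A) Let $W$ be an $L$-invariant subspace of $V$. Solve $(H,X/W)$ at the image of $v$. This gives a coset $X_0$ of $W$, its stabilizer $H_0$, and $h\in H$ with $hv\in X_0$. Then solve $(H_0,X_0)$ at $hv$. Both $X_0$ and $H_0$ depend only on $Hv$, and $Hv\cap X_0$ is a single $H_0$-orbit. So the point obtained depends only on $Hv$. Its stabilizers in $H_0$ and in $H$ agree.

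(B) Let $K$ be a normal subgroup of $H$ with transversal $h_1,\dots,h_r$. Solve $(K,X)$ at each $h_jv$. We obtain the representatives of all $K$-orbits in $Hv$, and we let $v^\flat$ be the lexicographically first of them. Each $j$ that leads to $v^\flat$ gives an element $g_j\in Kh_j$ with $g_jv=v^\flat$. The stabilizer of $v^\flat$ in $H$ is generated by its stabilizer in $K$ and the elements $g_jg_{j'}^{-1}$.

(C) Suppose that $L$ is abelian and irreducible. Then $L$ spans a field $F$, and $V$ has dimension one over $F$. Let $K$ be the kernel of $H\to L$.

If $K$ acts non-trivially on $X$, the translations it induces form a non-zero invariant subspace, and hence all of $V$. Take $v^\flat=0$. For each generator $h$ of $H$ find $k_h\in K$ with $k_hh\cdot0=0$. The elements $k_hh$ and the kernel of the action generate the stabilizer of $0$.

If $K$ acts trivially and $L=1$, take $v^\flat=v$. If $K$ acts trivially and $L\ne1$, then $H$ acts through a cyclic group with a unique fixed point $o$, which we find by linear algebra. Put $o^\flat=o$. Let $\gamma$ be the selected primitive element of $F$, let $w$ be the first basis vector of $V$, and put $q=[F^\times:L]$. For $v\neq o$, a discrete logarithm gives $v=o+\gamma^aw$. Take $v^\flat=o+\gamma^{a\bmod q}w$. Its stabilizer is $K$.

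In all of these cases, Lemma~\ref{names}(2) supplies the required elements of $H$.

The algorithm is now as follows. If $L$ is reducible, use (A) with the subspace given by Theorem~\ref{ronyai}. If $L$ is irreducible and abelian, use (C). Otherwise apply Lemma~\ref{linear}.
\begin{itemize}
\item In case (1) of that lemma, use (B) with the kernel $K$ of the action on the $k$ summands. Its index is at most $k^c$. Solve each problem for $K$ by applying (A) along the flag $V_1\subset V_1\oplus V_2\subset\cdots$. This leads to at most $k^{c+1}$ problems of dimension $m/k$.
\item In case (2), use (B) with the preimage of the abelian subgroup. Only (A) and (C) are needed after that, and they lead to at most $m^{c_1+1}$ base cases in total.
\end{itemize}
The invariant subspaces and normal subgroups chosen depend only on the group and the action at hand, so the reductions apply as stated.

Put $c_2=1+\max(c,c_1)$. By induction on $m$ there are at most $m^{c_2}$ base cases, because
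$$m_1^{c_2}+m_2^{c_2}\le(m_1+m_2)^{c_2}\qquad\text{and}\qquad k^{c+1}(m/k)^{c_2}\le m^{c_2}.$$
The recursion has depth $O(m)$. Every problem in it concerns a subgroup of $H$ acting on an affine subquotient of $X$, so the work at each node is polynomial.
\end{proof}

\section{Matrix units and Fourier transforms}

We begin with the operators that deal with non-monomial representations of solvable groups. Let $p$ be a prime and $\zeta=e^{2\pi i/p}$. On the space with basis $\ket{u}$, $u\in\F_p^m$, define
$$X^a\ket{u}=\ket{u+a},\qquad Z^b\ket{u}=\zeta^{b\cdot u}\ket{u}\qquad(a,b\in\F_p^m).$$
Write $X_j,Z_j$ for the operators attached to the $j$-th basis vector. Let $\CC(p,m)$ be the group generated by $\mu_{8p}$ and the following \emph{gates}:
\begin{itemize}
\item the affine permutations of the basis;
\item the Fourier transform on one coordinate;
\item the diagonal operators with entries $\zeta^{q(u)}$, where $q$ is a polynomial of degree at most $2$, if $p$ is odd;
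\item the diagonal operators with entries $i^{q(u)}$, where $q$ is an integral quadratic form with even mixed coefficients, if $p=2$.
\end{itemize}
The gates form an efficient family, and so do their inverses and transposes. The next lemma is standard; compare \cite{HDD} and \cite{CCLL}. We recall the proof because the exact scalars matter to us.

\begin{lemma}\label{clifford}
\begin{enumerate}
\item Let $X_j',Z_j'$ be scalar multiples of operators $X^aZ^b$. Suppose that their $p$-th powers are $1$ and that they satisfy the commutation relations of the $X_j,Z_j$. Then one can find in deterministic polynomial time a product of gates that conjugates each $X_j$ to $X_j'$ and each $Z_j$ to $Z_j'$.
\item The group $\CC(p,m)$ is finite and its scalars are $\mu_{8p}$. Its elements have unique encodings for which the group operations take time polynomial in $m$ and $\log p$.
\end{enumerate}
\end{lemma}

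\begin{proof}
(1) The pairs $(a,b)$ belonging to the $X_j',Z_j'$ are the columns of a symplectic matrix. Conjugation by gates induces on these pairs the block diagonal symplectic matrices, the block unitriangular ones of one kind, and the standard Weyl element on each coordinate. Gaussian elimination writes any symplectic matrix as a short product of these. The corresponding product of gates has the required effect up to factors in $\mu_p$. These are removed by a further conjugation by some $X^aZ^b$.

(2) Suppose that a product of gates is a scalar $\lambda$. Then $\lambda$ is its $(0,0)$ entry. Expand this entry, with one summation variable for each Fourier transform. Up to a positive factor, the result is a sum of $\zeta^{q}$, or of $i^{q}$, over an affine space over $\F_p$, where $q$ is a function of the kind above plus a constant.

For odd $p$, completing squares turns this sum into a product of Gauss sums, a power of $p$ and a power of $\zeta$. For $p=2$, summing over one variable gives a factor $1+i^a(-1)^{y}$, where $y$ is an affine function of the other variables. If $a$ is even, this factor imposes an affine equation. If $a$ is odd, it equals $(1\pm i)\,i^{\mp y^2}$. In both cases the remaining sum has the same form. Since $|\lambda|=1$, we conclude that $\lambda\in\mu_{8p}$, and we can compute $\lambda$ in polynomial time.

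An element of $\CC(p,m)$ is determined up to a scalar by its action on the $X_j,Z_j$. Encode it by this action and by its ratio to the product of gates found in (1). The computation just described gives the encodings of products and inverses.
\end{proof}

\begin{notation}\label{triple}
A \emph{triple} $\tau=(S,N,\psi)$ consists of a framed black-box group $S\in\G$, a normal subgroup $N$, and an $S$-invariant linear character $\psi$ of $N$, given on generators. Put
$$e_\psi=\frac1{|N|}\sum_{z\in N}\psi(z)^{-1}z,\qquad \A(\tau)=\C S\,e_\psi.$$
The algebra $\A(\tau)$ has the basis $re_\psi$, where $r$ runs through the least elements of the cosets of $N$. We represent $re_\psi$ by the state $\ket{r}$.

If $N\ne S$, let $E/N$ be the chief factor of $S$ given by Lemma~\ref{names}(3). Let $\Theta$ be the set of classes of irreducible representations of $E$ whose restriction to $N$ is a multiple of $\psi$. The group $S$ acts on $\Theta$, the class $s\theta$ being that of $e\mapsto\theta(s^{-1}es)$. We write $S_\theta$ for the stabilizer of $\theta$.
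\end{notation}

\begin{lemma}\label{chief}
The classes $\theta\in\Theta$ can be encoded, and represented by unitary matrices on spaces $W_\theta$ of dimension $d_\theta$, so that the following hold uniformly in $\tau$.
\begin{enumerate}
\item $\Theta$ is an invariant subset of an affine space over a prime field, on which $S$ acts by efficiently computable affine transformations.
\item The isometry $\ket{e}\mapsto\sum_\theta\sqrt{d_\theta/[E:N]}\,\ket{\theta}\ket{\theta(e)}$ is efficient. Here $e$ runs through the least elements of the cosets of $N$ in $E$.
\item For $s\in S$ and $\theta\in\Theta$ there is a unitary map $J=J(s,\theta)\colon W_\theta\to W_{s\theta}$ such that
$$J\theta(e)J^{-1}=(s\theta)(ses^{-1})\qquad(e\in E).$$
These maps, their inverses and their transposes form efficient families.
\item For each $\theta$ there is a finite group $\CC_\theta$ of unitary operators on $W_\theta$, with unique encodings, polynomial-time operations and a known group of scalars. It contains $J(s,\theta)$ for every $s\in S_\theta$. The encoding of $J(s,\theta)$ is efficient, and so is a factorization of $\theta(e)$ as a root of unity times an element of $\CC_\theta$.
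\end{enumerate}
\end{lemma}

\begin{proof}
Factoring out $\ker\psi$, whose cosets we can name, we may assume that $\psi$ is faithful. Then $N$ is central in $S$. In (2) we may use any efficiently computed transversal of $N$ in $E$, because a change of transversal is an efficient bijection followed by a phase. There are three cases.

\emph{Case 1: $E$ is abelian.} Let $a_1,\dots,a_m$ lift the basis of $E/N\cong\F_p^m$. Extend $\psi$ to a character $\theta_0$ of $E$ by choosing a $p$-th root of each $\psi(a_j^p)$. Then $\Theta$ consists of the characters $\theta_x$, $x\in\F_p^m$, with $\theta_x(a_j)=\theta_0(a_j)\zeta^{x_j}$. The action of $S$ on the vectors $x$ is affine. The map in (2) is a phase followed by the Fourier transform of $\F_p^m$. Take $J(s,\theta)=1$ and $\CC_\theta=1$.

\emph{Case 2: $E/N$ is abelian and $E$ is not.} The function $\psi([e,e'])$ is an $S$-invariant alternating form on $E/N$. It is non-degenerate because $E/N$ is a chief factor. Choose lifts $x_j,y_j$, $1\le j\le m$, of a symplectic basis, normalized to have the commutation relations of $X_j,Z_j$. Choose $p$-th roots $\alpha_j$ of $\psi(x_j^p)$ and $\beta_j$ of $\psi(y_j^p)$. Then
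$$\theta(x_j)=\alpha_jX_j,\qquad\theta(y_j)=\beta_jZ_j,\qquad\theta(z)=\psi(z)\quad(z\in N)$$
defines an irreducible representation of degree $p^m$. Since $[E:N]=p^{2m}$, it is the only member of $\Theta$, and (1) is trivial. Up to known phases, the map in (2) is
$$\ket{a}\ket{b}\mapsto p^{-m/2}\ket{X^aZ^b}=p^{-m/2}\sum_u\zeta^{b\cdot u}\ket{u+a}\ket{u}.$$
This is a Fourier transform followed by an addition. As $\psi$ is $S$-invariant, the operators $\alpha_j^{-1}\theta(sx_js^{-1})$ and $\beta_j^{-1}\theta(sy_js^{-1})$ satisfy the hypotheses of Lemma~\ref{clifford}(1). This gives $J(s,\theta)$. Take $\CC_\theta=\CC(p,m)$.

\emph{Case 3: $E/N$ is a direct product of $k$ copies of a non-abelian simple group $T$.} Let $D_1,\dots,D_k$ be the derived subgroups of the preimages of the simple factors. As in the proof of Lemma~\ref{linear} they commute with one another, and $E=ND_1\cdots D_k$. Each $D_j$ is a perfect central extension of $T$. Its order is therefore bounded in terms of $\ell$, and we can list its elements.

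Let $\Theta_j$ be the set of classes of irreducible representations of $D_j$ that agree with $\psi$ on $D_j\cap N$. Then $\Theta=\Theta_1\times\dots\times\Theta_k$, with
$$\theta(zg_1\cdots g_k)=\psi(z)\,\theta_1(g_1)\otimes\dots\otimes\theta_k(g_k)\qquad(z\in N,\ g_j\in D_j).$$
The group $S$ permutes the disjoint union $\Omega$ of the $\Theta_j$. Identifying $\theta$ with the indicator vector of $\{\theta_1,\dots,\theta_k\}$ in $\F_2^\Omega$ gives (1).

Up to unitary conjugacy, only finitely many matrix groups can occur as $\theta_j(D_j)$. Fix, once and for all, one group $\Lambda$ with algebraic entries from each class, and choose the matrices of $\theta_j$ so that its image is one of these. The map in (2) is then a tensor product of $k$ unitary matrices from a fixed finite list.

Let $\Lambda^*$ be the normalizer of $\Lambda$ in the special unitary group. It is finite by Schur's lemma, and it contains $\Lambda$ because $\Lambda$ is perfect. Suppose that $sD_js^{-1}=D_{j'}$. Then $\theta_j$ and $g\mapsto(s\theta)_{j'}(sgs^{-1})$ are equivalent representations of $D_j$. So they have the same image $\Lambda$ and are intertwined by an element of $\Lambda^*$, which we find by inspection. Let $J(s,\theta)$ be the tensor product of these intertwiners, followed by the permutation $j\mapsto j'$ of the tensor factors.

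To define $\CC_\theta$, discard the factors of dimension one. Let $M$ be the least common multiple of the degrees of the groups $\Lambda$. Let $\CC_\theta$ be generated by $\mu_M$, the groups $\Lambda^*$ acting on the individual factors, and the permutations of factors having the same $\Lambda$. Fix representatives for each $\Lambda^*$ modulo scalars. An element of $\CC_\theta$ is then uniquely the product of an element of $\mu_M$, a tensor product of representatives and a permutation. These data are multiplied by means of fixed tables, and (3) and (4) follow.
\end{proof}

\begin{notation}\label{child}
For $\theta\in\Theta$ put
$$\widehat S=\{(k,T)\in S_\theta\times\CC_\theta \mid T\theta(e)T^{-1}=\theta(kek^{-1})\text{ for all }e\in E\},
\qquad \widehat N=\{(k,T)\in\widehat S\mid k\in E\}.$$
By Schur's lemma, $\widehat S$ is a central extension of $S_\theta$ by the scalars of $\CC_\theta$. In particular $\widehat S\in\G$. For $(e,T)\in\widehat N$ the equation
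$$\theta(e)=\widehat\psi(e,T)\,T$$
defines a linear character $\widehat\psi$ of $\widehat N$, and this character is $\widehat S$-invariant. To frame $\widehat S$, lift the standard frame of $S_\theta$ by $k\mapsto(k,J(k,\theta))$, taking powers of the lifted generator in each step of prime order. Then append a frame of the group of scalars.

We obtain a triple $\tau_\theta=(\widehat S,\widehat N,\widehat\psi)$ with $[\widehat S:\widehat N]=[S_\theta:E]$. By Proposition~\ref{orbits} and Lemma~\ref{chief}, it is an efficient function of $\tau$ and $\theta$ whenever $\theta=\theta^\flat$. Finally, let $R_\theta$ be the set of least elements of the left cosets of $S_\theta$ in $S$. For $Y\in\End(W_\theta)$, let $f_\theta(Y)$ be the element of $\C E$ that acts as $Y$ in $\theta$ and as $0$ in every other irreducible representation.
\end{notation}

We can now describe the matrix units contributed by one chief factor.

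\begin{proposition}\label{units}
There is an isomorphism of $*$-algebras
$$\Psi\colon\A(\tau)\longrightarrow\bigoplus_{\theta=\theta^\flat}M_{R_\theta}(\C)\otimes\End(W_\theta)\otimes\A(\tau_\theta)$$
such that, for $s,t\in R_\theta$, $(k,T)\in\widehat S$ and $Y\in\End(W_\theta)$,
\begin{equation}\label{Psi}
\Psi\bigl(s\,k\,f_\theta(Y)\,t^{-1}\bigr)=E_{st}\otimes TY\otimes(k,T)e_{\widehat\psi}.
\end{equation}
Here the $E_{st}$ are the standard matrix units of $M_{R_\theta}(\C)$.
\end{proposition}

\begin{proof}
Put $\varepsilon_\theta=f_\theta(1)$. These idempotents are orthogonal, their sum over $\Theta$ is $e_\psi$, and $s\varepsilon_\theta s^{-1}=\varepsilon_{s\theta}$. So the sums over the orbits of $S$ are central idempotents of $\A(\tau)$. In the ideal belonging to the orbit of $\theta$, the elements $s\varepsilon_\theta t^{-1}$ with $s,t\in R_\theta$ are matrix units. This ideal is therefore the algebra of matrices over $\varepsilon_\theta\C S\varepsilon_\theta=\C S_\theta\,\varepsilon_\theta$.

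For $k\in S_\theta$ choose $T$ with $(k,T)\in\widehat S$, and put $\Phi(k)=T\otimes(k,T)e_{\widehat\psi}$. A scalar $\lambda\in\CC_\theta$ has $\widehat\psi(1,\lambda)=\lambda^{-1}$, so $\Phi(k)$ does not depend on the choice of $T$. Thus $\Phi$ is a homomorphism into the unitary group of $\End(W_\theta)\otimes\A(\tau_\theta)$. We extend it linearly to $\C S_\theta$.

For $e\in E$ we have $\Phi(e)=\theta(e)\otimes1$, and hence $\Phi(f_\theta(Y))=Y\otimes1$. It follows that $\Phi$ maps $\C S_\theta\,\varepsilon_\theta$ onto $\End(W_\theta)\otimes\A(\tau_\theta)$. Both algebras have dimension $d_\theta^2[S_\theta:E]$, so this is an isomorphism. Define $\Psi(syt^{-1})=E_{st}\otimes\Phi(y)$ for $y\in\C S_\theta\,\varepsilon_\theta$.
\end{proof}

\begin{theorem}\label{main}
Fix $\ell$. There is a quantum algorithm with the following property. Its input is a black-box group $G\in\G$, given by generators, and a number $\epsilon>0$. With probability at least $1-\epsilon$ it outputs a quantum circuit that implements a Fourier transform \eqref{FT} of $G$ with error at most $\epsilon$. The running time and the size of the circuit are polynomial in the length of the list of generators, in bits, and in $\log(1/\epsilon)$.

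The degree $d_\rho$ is an efficient function of the label $\rho$, and the indices $i,j$ run through $1,\dots,d_\rho$.
\end{theorem}

\begin{proof}
Make the two preliminary choices of Section~2. For a triple $\tau=(S,N,\psi)$ we construct the map
\begin{equation}\label{FTtau}
\ket{r}\longmapsto\sum_\rho\sqrt{\frac{d_\rho}{[S:N]}}\,\ket{\rho}\ket{\rho(re_\psi)},
\end{equation}
where $\rho$ runs through a complete set of inequivalent irreducible $*$-representations of $\A(\tau)$. For $\tau=(G,1,1)$ this is \eqref{FT}. If $S=N$ then $r=1$, and we just erase it. Otherwise we perform one \emph{round}, which has three steps. Put $c_\theta=\sqrt{d_\theta/[E:N]}$.

\emph{Step 1.} Write $r=xez$, where $x$ is least in $rE$, the element $e\in E$ is least in $eN$, and $z\in N$. The map $r\mapsto(x,e)$ is an efficient bijection with efficient inverse. Replace $\ket{r}$ by $\psi(z)\ket{x}\ket{e}$ and apply Lemma~\ref{chief}(2). With $Y_\theta=\theta(ez)$, the state becomes
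$$\sum_{\theta\in\Theta}c_\theta\ket{x}\ket{\theta}\ket{Y_\theta},\qquad\text{while}\qquad re_\psi=\sum_{\theta\in\Theta}x\,f_\theta(Y_\theta).$$

\emph{Step 2.} The following data are efficient functions of $(x,\theta)$, by Proposition~\ref{orbits} and Lemmas~\ref{names} and~\ref{chief}:
\begin{itemize}
\item $\eta=\theta^\flat$, the triple $\tau_\eta=(\widehat S,\widehat N,\widehat\psi)$, and the element $t\in R_\eta$ with $t\eta=\theta$;
\item the factorization $xt=sk$ with $s\in R_\eta$ and $k\in S_\eta$;
\item the factorization $(k,T)=\widehat r\,\widehat z$, where $T=J(k,\eta)$, the element $\widehat r$ is least in its coset of $\widehat N$, and $\widehat z\in\widehat N$.
\end{itemize}
Put $J=J(t,\eta)$. Controlled by $(x,\theta)$, apply the unitary map
$$\ket{Y}\longmapsto\widehat\psi(\widehat z)\,\ket{TJ^{-1}YJ}.$$
Apart from the phase, it acts as $TJ^{-1}$ on the row register and as the transpose of $J$ on the column register. So it is efficient by Lemma~\ref{chief}(3).

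\emph{Step 3.} Replace $(x,\theta)$ by $(\eta,s,t,\widehat r)$. This is a bijection with efficient inverse. Indeed $\theta=t\eta$, the first coordinate of $\widehat r$ determines the coset $kE$, and $x$ is the least element of $skt^{-1}E$.

To identify the result, note that $f_\theta(Y)=t\,f_\eta(J^{-1}YJ)\,t^{-1}$. By \eqref{Psi},
$$\Psi\bigl(x\,f_\theta(Y)\bigr)=\Psi\bigl(s\,k\,f_\eta(J^{-1}YJ)\,t^{-1}\bigr)
=E_{st}\otimes\widehat\psi(\widehat z)\,TJ^{-1}YJ\otimes\widehat r\,e_{\widehat\psi}.$$
Moreover $c_\theta=c_\eta$. The round therefore acts as
$$\ket{r}\longmapsto\sum_{\eta=\eta^\flat}c_\eta\,\ket{\eta}\ket{\Psi_\eta(re_\psi)},$$
where $\Psi_\eta$ is the $\eta$-component of $\Psi$, written in the basis $E_{st}\otimes E_{ij}\otimes\widehat r\,e_{\widehat\psi}$. No other information remains in any register.

Now apply \eqref{FTtau} for $\tau_\eta$ to the register holding $\widehat r$, controlled by $\eta$. By Proposition~\ref{units}, the maps $\rho=(1\otimes1\otimes\widehat\rho\,)\circ\Psi_\eta$ form a complete set of inequivalent irreducible $*$-representations of $\A(\tau)$, as $\widehat\rho$ runs through those of $\A(\tau_\eta)$. We give $\rho$ the label $(\eta,\widehat\rho\,)$. Since $d_\rho=[S:S_\eta]\,d_\eta\,d_{\widehat\rho}$, we have
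$$c_\eta^2\,\frac{d_{\widehat\rho}}{[\widehat S:\widehat N]}
=\frac{d_\eta\,d_{\widehat\rho}}{[E:N]\,[S_\eta:E]}=\frac{d_\rho}{[S:N]}.$$
By induction on $[S:N]$, we have constructed \eqref{FTtau}.

It remains to bound the cost. Let $n$ be the length of the encodings of elements of $G$. The index $[S:N]$ is at least halved in each round, so there are at most $n$ rounds. After $j$ rounds the current group is a subgroup of a direct product
$$G\times\CC_{\eta_1}\times\dots\times\CC_{\eta_j}.$$
Every chief factor used has order at most $2^n$, so each extra coordinate takes $O(n^2)$ bits. Products and inverses are computed coordinatewise. In particular, a group operation never calls the algorithms of earlier rounds, and all triples have descriptions of polynomial size.

The current triple is obtained from the partial label $(\eta_1,\dots,\eta_j)$ by $j$ applications of the efficient function of Notation~\ref{child}. It is thus an efficient function of that label, and each round can compute it, use it and uncompute it. We pad the registers to a common length and let a round do nothing once $S=N$. The whole map is then a product of polynomially many efficient isometries. We implement each with error $\epsilon$ divided by their number.

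Finally, a row or column index is a sequence of elements of the sets $R_\eta$ and basis vectors of the spaces $W_\eta$. By Lemma~\ref{names}(1) we can compute the number $d_\rho$ of such sequences and convert them into the integers $1,\dots,d_\rho$.
\end{proof}

\begin{remark}
If $G$ is supersolvable, all the chief factors that occur have prime order, so only Case~1 of Lemma~\ref{chief} arises. A label then determines a subgroup $H$ with a linear character $\theta$ that induces irreducibly to $G$. In other words, $(H,\ker\theta)$ is a Shoda pair. The matrix units are $se_\theta t^{-1}$, with $s,t$ in a transversal of $H$, and these are the complex counterparts of the matrix units of \cite{JOR}. Case~2 is already needed for $\SL(2,3)$. There it occurs for the quaternion subgroup modulo its centre, and the next round separates the three representations of degree $2$.
\end{remark}

\section{Representations on a quantum computer}

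For groups given concretely, the oracles can be replaced by circuits.

\begin{corollary}
The Fourier transform of a solvable permutation group of degree $m$ has quantum circuits of size polynomial in $m$ and $\log(1/\epsilon)$. That of a solvable subgroup of $\GL_m(\F_q)$ has circuits of size polynomial in $m$, $\log q$ and $\log(1/\epsilon)$. In both cases the circuits can be found from generators in quantum polynomial time. The same holds for groups in $\G$.
\end{corollary}

Theorem~\ref{main} also gives access to the individual representations, although their degrees may be exponentially large. Part (3) of the next corollary is the generalized phase estimation of \cite{Har}, which takes a circuit for the Fourier transform as its input.

\begin{corollary}
Let $G\in\G$ be a black-box group.
\begin{enumerate}
\item The matrices $\rho(g)$, indexed by a label $\rho$ and an element $g\in G$, form an efficient family.
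\item A label $\rho$ can be sampled in quantum polynomial time from the Plancherel distribution $d_\rho^2/|G|$, with exponentially small error.
\item Let $U$ be a unitary representation of $G$ whose operators $U(g)$ form an efficient family. Then the measurement that decomposes $U$ into its isotypic components can be performed in quantum polynomial time, with exponentially small error. This applies in particular to tensor products of irreducible representations.
\end{enumerate}
\end{corollary}

\begin{proof}
The Fourier transform turns left multiplication by $g$ into the action of $\rho(g)$ on the row index. Applying this to $\ket{\rho}\ket{i}\ket{1}$ gives (1). For (2), transform $\ket{1}$ and measure the label.

For (3), the digits of the frame allow us to prepare the uniform superposition over $G$. So the isometry
$$\ket{v}\longmapsto|G|^{-1/2}\sum_{g\in G}\ket{g}\,U(g^{-1})\ket{v}$$
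is efficient. It intertwines $U$ with left multiplication on the first register. Apply the Fourier transform to that register, measure the label, and undo both maps.
\end{proof}

\begin{remark}
The degree of the polynomial in Theorem~\ref{main} grows with $\ell$, and the theorem does not cover groups with unbounded alternating or Lie-type composition factors. An extension to all finite groups would have a strong consequence. Let $G$ be the semidirect product of $B=\F_2^{\binom m2}$ by the symmetric group of degree $m$. A graph on $m$ vertices is a linear character $\theta$ of $B$, and the unit vector proportional to $e_\theta$ is easy to prepare. If the graph has no non-trivial automorphism, then $e_\theta$ lies in a single simple component of $\C G$, namely that of the induced character $\theta^G$. Two such graphs give the same component if and only if they are isomorphic. Hence a polynomial-time Fourier transform for these groups would decide the isomorphism of rigid graphs in quantum polynomial time.
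\end{remark}

\end{document}
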